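\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title{Unique ergodicity of closed one-forms with prescribed periods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the theorem of Masur and Veech remains true when the absolute periods are prescribed: for every translation surface with simple zeros and almost every horizontal displacement of its zeros, each minimal component of the vertical flow is uniquely ergodic. Nothing is assumed about the periods. We deduce the same property for exact perturbations of an arbitrary closed Morse one-form, and for interval exchanges with simple singularities and prescribed translation lengths.
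\end{abstract}
\maketitle

\section{Introduction}

\subsection{Overview}

Masur \cite{Ma82} and Veech \cite{Ve82} proved that almost every irreducible interval exchange is uniquely ergodic. Which subfamilies inherit this property is a standing question, raised for instance in \cite{MW,AB}. We study it for the families obtained by fixing the absolute periods of the underlying closed one-form. These are the leaves of the real isoperiodic foliation, also called real Rel. For area preserving flows on surfaces, they are the families reached by Hamiltonian perturbations. Fubini's theorem answers the question for almost every choice of periods, but says nothing about a given one.

The general tool for subfamilies is the non-divergence of horocycles, which goes back to \cite{KMS}. Minsky and Weiss \cite{MW} use it to treat a line near a uniquely ergodic point, provided that the direction of the line has non-zero symplectic pairing with that point. Weiss applied this to the rational subspaces that are not isotropic, see \cite{DS}. Isoperiodic directions form the kernel of the pairing, so the method never applies to them. Along these directions minimality itself can fail in intricate ways \cite{McM,HW}.

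The earlier results that we know in this case concern branched covers of a fixed uniquely ergodic flow. Veech \cite{Ve69} treated double covers of a torus branched over two points, and Ospina \cite{Os} all genus two covers of a torus with two simple zeros. Baron and Shuvaeva \cite{BS} proved a conjecture of Chaika on cyclic covers along a slit of a uniquely ergodic surface. In that last work only the two branch points move, so it is not a special case of what follows.

Here we settle the question on every leaf of the principal stratum, in every genus. There is no base flow, and the periods may be Liouville numbers, satisfy rational relations, or have zero Sah--Arnoux--Fathi invariant.

\subsection{Statement of results}

Let $X$ be a closed translation surface of genus $g\geq2$ whose zeros $z_1,\dots,z_s$ are simple, so that $s=2g-2$. For $v$ in a small cube $V\subset\R^s$ around the origin, let $X_v$ be the surface obtained by moving each $z_j$ horizontally by $v_j$ while keeping the absolute periods fixed (see \S\ref{ss:schiffer}). The vertical flow decomposes $X_v$ into cylinders and minimal components. A minimal component is \emph{uniquely ergodic} if its regular leaves carry exactly one invariant probability measure.

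\begin{theorem}\label{t:main}
For every such $X$ and Lebesgue almost every $v\in V$, each minimal component of the vertical flow of $X_v$ is uniquely ergodic.
\end{theorem}

\begin{corollary}\label{c:morse}
Let $\zeta$ be a smooth closed one-form with Morse zeros on a closed oriented surface. For each saddle $p_j$, let $h_j$ be a smooth function equal to $1$ near $p_j$ and to $0$ near the other zeros. For almost every small $v$, each minimal component of the foliation defined by $\zeta+\sum v_j\,dh_j$ is uniquely ergodic.
\end{corollary}

An interval exchange with permutation $\pi$ and length vector $\lambda$ has translation vector $\Omega_\pi\lambda$, where $\Omega_\pi$ is the usual antisymmetric matrix.

\begin{corollary}\label{c:iet}
Let $\pi$ be an irreducible permutation whose suspensions belong to a principal stratum $\mathcal H(1,\dots,1)$. Let $\mathcal A$ be an affine subspace whose direction contains $\ker\Omega_\pi$. For almost every positive $\lambda\in\mathcal A$, each minimal component of the interval exchange $(\pi,\lambda)$ is uniquely ergodic.
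\end{corollary}

The subspace $\mathcal A$ may be isotropic, as are those called rich in \cite{DS}. The conjectures of \cite{DS} on how often such exchanges are minimal are not addressed here.

\begin{remark}\label{r:sharp}
One cannot assert minimality, since a vertical cylinder survives all small isoperiodic deformations. The exceptional set can be uncountable, even modulo the trivial direction $(1,\dots,1)$, see \cite{Ve69}.

The hypothesis on the zeros cannot be dropped. Take $Y\in\mathcal H(2)$ with minimal, non-uniquely ergodic vertical flow \cite{Kea}, and a double cover branched over the zero and one regular point. All nearby isoperiodic deformations of this cover in $\mathcal H(5,1)$ still cover $Y$. Every invariant measure of $Y$ lifts to each of their minimal components, so none of these is uniquely ergodic.
\end{remark}

\section{Notations}

\begin{itemize}
\item $X$ has area one, and $\omega=dx+i\,dy$ is its holomorphic form. Leaves are vertical and oriented upwards. A leaf is \emph{regular} if it does not run into a zero.
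\item $|\cdot|$ is Lebesgue measure. On a non-vertical geodesic it is the measure $|dx|$. Cubes have their sides parallel to the axes.
\item The \emph{clearance} of a subset of $X_v$ is the infimum of the lengths of the horizontal segments joining it to a zero.
\item Most objects depend on an index $n$, often omitted. We write $A\lesssim B$ or $B\gtrsim A$ for $A_n=O(B_n)$, $A\asymp B$ if $A\lesssim B\lesssim A$, and $A\ll B$ for $A_n=o(B_n)$. We pass to subsequences without changing the notation.
\end{itemize}

\section{Strategy of the proof}

Suppose that Theorem \ref{t:main} fails on a set $E$ of positive measure. We will construct arbitrarily many disjoint, pairwise non-isotopic closed geodesics on one of the surfaces $X_v$, which is impossible. They are nearly vertical, and we call them gates. The mass of a gate is its transverse measure.

{\bf Step 1. A first gate.} A gate of small mass $\delta$ is heavy if every definite part of it sweeps a definite area before returning, along leaves whose Birkhoff averages are close to a fixed number $a$. A theorem of Vorobets provides a first heavy gate. For $v\in E$ we choose a point $y(v)$ whose average is far from $a$.

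{\bf Step 2. Traps.} The leaf of $y(v)$ needs a time much longer than $1/\delta$ to reach a heavy gate. On the way it passes very close to zeros on both sides. For most $v$, two consecutive close passes occur at the same zero. As this zero is simple, they produce a cylinder that the leaf must cross. Its core is a new gate, of mass $\eps\ll\delta$.

{\bf Step 3. The new gate is heavy.} The leaves enter this cylinder through a hole of size $\eps$, and a Schiffer variation moves the hole. For most positions, a leaf issued from the new gate crosses the previous one at least a constant times $\delta/\eps$ times before returning. Moving the hole also changes the dynamics, so this is not a statement about a fixed map. It is the main estimate of the paper, and it is proved in Section \ref{s:hole}.

Steps 2 and 3 are then repeated, on smaller and smaller cubes of parameters.

\section{Preliminary results and objects}

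\subsection{Schiffer variations along horizontal twins}\label{ss:schiffer}

Choose $r_0>0$ such that the closed balls of radius $10r_0$ around the zeros are disjoint standard cones, and put $V=(-r_0,r_0)^s$. The horizontal separatrices cut the cone at $z_j$ into two lower half-discs $P_1,P_2$ and two upper half-discs $P_1',P_2'$. Let $u$ be the horizontal coordinate on their diameters. The surface $X_v$ is defined by gluing
\begin{equation}\label{eq:glue}
\begin{aligned}
&P_1\text{ to }P_1'\ \text{ and }\ P_2\text{ to }P_2'&&\text{along }u<v_j,\\
&P_1\text{ to }P_2'\ \text{ and }\ P_2\text{ to }P_1'&&\text{along }u>v_j,
\end{aligned}
\end{equation}
the labels being chosen so that $X_0=X$. This is the Schiffer variation along two horizontal twin segments, see \cite{CDF,ACD}. All the surfaces $X_v$ are identified outside the diameters.

If $\|v-v'\|_\infty\leq\rho$, then $X_{v'}$ is obtained by regluing $X_v$ along horizontal segments of length at most $\rho$ issued from the zeros. Hence a subset of $X_v$ of clearance greater than $\rho$ \emph{persists}: it is also a flat subset of $X_{v'}$, and its clearance decreases by at most $\rho$.

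\subsection{Strips}

Let $P$ be a half-disc at $z_i$ and let $r<r_0$. Push the segment $|u-v_i|<r$ of its diameter vertically, into $P$ and beyond, until it first meets a zero. We call the immersed rectangle so obtained the \emph{$r$-strip of $P$}. It ends in a half-disc at some zero $z_j$, or goes on forever. In the first case, its \emph{offset} is the signed distance from its center line to $z_j$. An \emph{$(r,\theta)$-link} is an $r$-strip with $j\neq i$ and with offset at most $\theta r$ in absolute value.

\begin{lemma}\label{l:link}
\begin{enumerate}
\item Suppose that $\|v-v'\|_\infty\leq r/10$ and that, in both $X_v$ and $X_{v'}$, the $r$-strip of $P$ has offset at most $r/10$ in absolute value. Then the two strips have the same length and end in the same half-disc, and their offsets differ by $(v'_j-v'_i)-(v_j-v_i)$.
\item Let $Q\subset V$ be a cube of side at least $r$ and let $\theta\leq1/10$. The set of $v\in Q$ such that $X_v$ has an $(r,\theta)$-link has measure at most $C\theta|Q|$, where $C$ depends only on $g$.
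\end{enumerate}
\end{lemma}

\begin{proof}
The open middle half of the strip of $X_v$ has clearance at least $r/2$, so it persists in $X_{v'}$. Its base is contained in that of the strip of $X_{v'}$, and it still ends at $z_j$. Thus the strip of $X_{v'}$ is not longer than that of $X_v$. By symmetry the lengths are equal, and (1) follows.

For (2), divide $Q$ into cubes of side between $r/20$ and $r/10$. By (1), in each of them the parameters for which a given half-disc starts a link lie in a slab of thickness $O(\theta r)$.
\end{proof}

\begin{definition}
Let $\delta_n\to0$. A sequence $X_{v_n}$ is \emph{generic at scale $\delta$} if there are $k_0$ and positive numbers $(\theta_k)_{k\geq k_0}$, independent of $n$, such that $X_{v_n}$ has no $(2^{-k}\delta_n,\theta_k)$-link for any $k\geq k_0$.
\end{definition}

\begin{remark}\label{r:generic}
Let $Q_n$ be cubes of side $\gtrsim\delta_n$, and let $E_n\subset Q_n$ satisfy $|E_n|\gtrsim|Q_n|$. Apply Lemma \ref{l:link} with $\sum\theta_k$ small. After removing at most half of $E_n$, every sequence $X_{v_n}$ with $v_n\in E_n$ is generic at scale $\delta$.
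\end{remark}

\subsection{Gates}

A \emph{gate} is a closed geodesic $\alpha$ that avoids the zeros and is neither vertical nor horizontal. Its \emph{mass} is $|\alpha|=|\Re\int_\alpha\omega|$, and its \emph{height} is $|\Im\int_\alpha\omega|$. We denote by $\tau_\alpha$ the first return time of the vertical flow to $\alpha$. A gate of height $\ell$ and clearance at least $\rho$ is the core of a cylinder of horizontal width $2\rho$. In particular $2\rho\ell\leq1$.

We use the following theorem of Vorobets \cite{Vo}: every closed translation surface of area one contains a cylinder of area at least $c_1$ and circumference at most $c_2$, where $c_1,c_2>0$ depend only on the genus.

\begin{lemma}\label{l:cyl}
A minimal component $N$ contains a sequence of cylinders of area $\gtrsim1$ whose cores are gates of mass $\delta_n\to0$ and height $\ell_n\to\infty$, with $\delta_n\ell_n\lesssim1$.
\end{lemma}

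\begin{proof}
The boundary of $N$ consists of vertical segments. Those having $N$ on their left and those having $N$ on their right have the same total length. Subdivide them and glue them in pairs by translations. We obtain a closed translation surface $\hat N$ with finitely many vertical seams, whose endpoints we mark.

Apply Vorobets' theorem to $\operatorname{diag}(e^n,e^{-n})\hat N$, cut the cylinder along the closed geodesics through the marked points, and keep the largest piece. The distance between the two sides of this piece is bounded below, while the lengths of the seams tend to zero. So for large $n$ it meets no seam, and it is a cylinder of $N$ with $\delta_n\lesssim e^{-n}$ and $\ell_n\lesssim e^n$. Minimality gives $\delta_n\neq0$. Finally $\ell_n\to\infty$, since closed geodesics of bounded length have finitely many periods.
\end{proof}

\section{Interval exchanges with a moving hole}\label{s:hole}

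Let $L\geq1$, $J=[0,L+1)$ and $J'=[0,L)$. For $t\in[0,L]$, the \emph{hole} is $[t,t+1)$, and $\iota_t:J\setminus[t,t+1)\to J'$ is the map that closes it:
\[\iota_t(x)=x\ \text{ if }x<t,\qquad\iota_t(x)=x-1\ \text{ if }x\geq t+1.\]
Let $F:J'\to J$ be an injective map that is a translation on each piece of a partition of $J'$ into at most $m$ half-open intervals. Put $T_t=F\circ\iota_t$ and fix $q\in J\setminus F(J')$. Let $O_t$ be the $T_t$-orbit of $q$, stopped at its first point in the hole if there is one. Its points are distinct.

\begin{proposition}\label{p:hole}
For every $m$ and $\theta>0$ there is $\xi>0$ such that, for all $L$, $F$ and $q$ as above,
\[|\{t\in[0,L]:\#O_t\leq\xi L\}|\leq\theta L.\]
\end{proposition}

In this section $C$ denotes constants depending only on $m$, and $o(L)$ is uniform in $F$ and $q$. Since $\#O_t\geq1$, we may assume that $L$ is large in terms of $m$ and $\theta$. We only consider parameters for which $O=O_t$ is finite, and we call $x^*$ its last point.

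\subsection{Gaps and clusters}

Let $\Delta$ be the set of endpoints of the intervals of $F$, and $\Delta'$ the set of endpoints of their images. As $J\setminus F(J')$ has measure one, all its points are within $1$ of $\Delta'$. Put
\[\Sigma_t=\{t,t+1\}\cup\{d\in\Delta:d\leq t\}\cup\{d+1:d\in\Delta,\ d\geq t\}.\]
This set has at most $m+4$ points. The map $T_t$ is a translation on each component of $J\setminus\Sigma_t$ other than the hole. On any interval $K$ contained in such a component,
\begin{equation}\label{eq:transport}
O\cap T_t(K)=T_t(O\cap K).
\end{equation}

A \emph{gap} is an interval between consecutive points of $O$. Given $M\geq2$, a \emph{cluster} is a maximal run of points of $O$ separated by gaps of length at most $M$. Its length is its diameter. The next lemma is the classical three-gap argument.

\begin{lemma}\label{l:gaps}
Let $k=2(m+4)$. The lengths of the gaps take at most $k$ values, and so do the lengths of the clusters.
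\end{lemma}

\begin{proof}
By \eqref{eq:transport}, a gap whose closure avoids $\Sigma_t$ is translated onto a gap. Likewise, a cluster whose convex hull is at distance more than $M$ from $\Sigma_t$ is translated onto a cluster. The orbit ends in the hole, so by iteration we reach a gap or cluster for which this condition fails. Each point of $\Sigma_t$ accounts for at most two such gaps and two such clusters.
\end{proof}

We choose scales by the pigeonhole principle, as in \cite{KMS} or in the archipelago lemma of \cite{ACD}. Fix a large $M_0$ and put $M_i=M_0^{8^i}$. For each $t$ there is $M\in\{M_0,\dots,M_k\}$ such that
\begin{equation}\label{eq:nogap}
\text{no gap has length in }(M,M^8].
\end{equation}
From now on we fix $M$ and consider the parameters satisfying \eqref{eq:nogap}. Let $\lambda$ be the length of the cluster of $x^*$, and let $e$ be the endpoint of this cluster that is farthest from $x^*$. The problem is symmetric under reflection, up to the convention at endpoints. So we only treat the parameters for which $e$ is the right endpoint.

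\subsection{Connections}

Let $b\geq10M$ and $w\geq1000b$. A \emph{$(b,w)$-connection} for $t$ is a piece $y_0,\dots,y_l$ of a $T_t$-orbit whose points are at mutual distances at least $w$, with $y_0$ within $2b$ of $\Delta'$ and $y_l$ within $2b$ of $\Delta$.

\begin{lemma}\label{l:conn}
If $\lambda\geq w$ and no cluster has length in $(b,w)$, then $e$ belongs to a $(b,w)$-connection.
\end{lemma}

\begin{proof}
Call \emph{tip} the right endpoint of a cluster of length more than $b$. Tips are at mutual distances at least $w$. The point $e$ is a tip and $x^*$ is not. Let $x$ be a tip and $K=[x-b-4M,x+4M]$. By \eqref{eq:nogap}, $O$ does not meet $(x,x+4M]$.

Suppose that $x$ is at distance more than $2b$ from $\Delta$. Then $T_t$ acts on $K$ by closing the hole, if $K$ meets it, and translating. This deletes at most the point $x^*$ and changes distances by at most $1$. To the left of $T_tx$, over a distance more than $b$, the gaps are therefore at most $2M$, hence at most $M$ by \eqref{eq:nogap}. There is no point of $O$ in $(T_tx,T_tx+M]$. So $T_tx$ is a tip.

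Suppose that $x$ is at distance more than $2b$ from $\Delta'$. Then $x=T_tx'$ with $x'\in O$. The configuration near $x'$ is obtained from that in $K$ by translating and possibly inserting the hole with the point $x^*$. As before, the cluster of $x'$ extends more than $b$ to the left. The only possible point of $O$ in $(x',x'+4M]$ is $x^*$. If $x'$ were not a tip, $x^*$ would be one. So $x'$ is a tip.

Iterate from $e$ in both directions until these conditions fail. They do fail, because $x^*$ is not a tip and $q$ is within $1$ of $\Delta'$.
\end{proof}

The \emph{word} of a connection is the list of the intervals of $F$ that contain $\iota_ty_0,\dots,\iota_ty_{l-1}$. Its \emph{type} consists of its word, a point $d'\in\Delta'$ within $2b$ of $y_0$, and a point $d\in\Delta$ within $2b$ of $y_l$.

\begin{lemma}\label{l:types}
Let $I\subset[0,L]$ be an interval with $|I|\leq w^2/100$. The connections for the parameters $t\in I$ have at most $C$ types. Two connections $(y_i)$, $(y_i')$ of the same type satisfy
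\begin{equation}\label{eq:close}
|y_i-y_i'|\leq4b+|I|/w+2\leq w/10.
\end{equation}
\end{lemma}

\begin{proof}
Consider two connections, for $t,t'\in I$, with the same $d'$. We show by induction that \eqref{eq:close} holds as long as the first $i$ letters of their words agree. The initial difference is at most $4b$. It changes only when one point is to the right of its hole and the other is not, and it then changes by $1$. By induction, this requires $y_i$ to be within $w/10$ of $I$. That happens for at most $|I|/w+2$ indices, which proves the claim.

Fix $d'$. Call a prefix \emph{critical} if it is the word of a connection, or if it has two different continuations among these words. If the word of $(y_i)$ has a critical prefix of length $i$, the claim shows that $y_i$ is at distance less than $w/2$ from $\Delta$. So a word has at most $m+1$ critical prefixes. It is determined by the choice made at each of them, namely to stop or to add one of at most $m$ letters. Hence there are at most $(m+1)^{m+1}$ words.
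\end{proof}

\subsection{Proof of Proposition \ref{p:hole}}

Put $\nu_i=4^{-i}/16$ for $0\leq i\leq k$, and $\kappa=\nu_k/2$. We estimate the measure of three sets of parameters.

\medskip
\emph{Case 1: $\lambda\leq M^4$.} Divide $[0,L]$ into intervals $[t_0,t_1]$ of length between $M^8/4$ and $M^8/2$. For $t\in[t_0,t_1]$, the map $T_t$ does not depend on $t$ outside $[t_0,t_1+1)$. So the first point of $O_t$ in that interval does not depend on $t$ either. By \eqref{eq:nogap} it lies in the cluster of $x^*$, hence within $M^4+1$ of $t$. These parameters have measure at most $CM^{-4}L$.

\medskip
\emph{Case 2: $M^4<\lambda\leq L^{1/2+\kappa}$.} Let $G$ be the power of $2$ with $G\leq\lambda<2G$. By Lemma \ref{l:gaps} there is $\nu\in\{\nu_0,\dots,\nu_k\}$ such that no cluster has length in
\[(b,w)=(G^{1-4\nu},G^{1-\nu}).\]
If $M_0$ is large, then $b\geq10M$ and $w\geq1000b$. By Lemma \ref{l:conn}, there is a connection for $t$ passing within $2G+1$ of $t$.

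Fix $G$, $\nu$, an interval $I$ as in Lemma \ref{l:types}, and a type. Fix one parameter $t'\in I$ with a connection $(y_i')$ of this type. For a connection $(y_i)$ of the same type for $t\in I$, put $n(t)=\#\{i<l:y_i>t\}$. The number $y_l-y_0+n(t)$ depends only on the word, so $|n(t)-n(t')|\leq8b$. By \eqref{eq:close}, $n(t)$ differs from $\#\{i<l:y_i'>t\}$ by at most one. Therefore at most $8b+2$ of the points $y_i'$ lie strictly between $t$ and $t'$.

Moreover $t$ is within $3G$ of one of the points $y_i'$. So $t$ is confined to a set of measure $CbG$. Summing over the types, and over $1+100L/w^2$ intervals $I$, gives $C(G^{2-4\nu}+G^{-2\nu}L)$. Summing over $G$ and $\nu$, these parameters have measure at most
\[C\big(L^{1-\nu_k}+M^{-8\nu_k}L\big).\]

\medskip
\emph{Case 3: $\lambda>L^{1/2+\kappa}$ and $\#O\leq\xi L$.} Divide $[L^{1/2+\kappa/2},L^{1/2+\kappa}]$ into $k+1$ intervals of equal logarithmic length. One of them, $(b,w)$, contains no cluster length. Fix it. For large $L$, Lemma \ref{l:conn} applies, and Lemma \ref{l:types} applies to $I=[0,L]$ with an error at most $5b$ in \eqref{eq:close}. Fix the type of the connection through $e$, and one parameter $t'$ with a connection $(y_i')$ of this type.

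The set $Z=\{y_0',\dots,y_l'\}\cup\Sigma_{t'}\cup\Delta'$ cuts $J$ into at most $L/w+C\leq b$ open intervals, which we call \emph{cells}. Consider a cell whose endpoints are in $\{y_0',\dots,y_{l-1}'\}\setminus\Sigma_{t'}$. It is translated by $T_{t'}$ onto a cell, its successor, unless its image contains a point of $\{y_0'\}\cup\Sigma_{t'}\cup\Delta'$. So all cells but $C$ have a successor. The indices of the endpoints increase at each step, so the cells form at most $C$ chains and no cycle.

Let $t\notin Z$, let $\mu$ be the distance from $t$ to the right end of its cell, and let $h$ be the number of cells in the chain of this cell. Suppose that $\mu>20b$. The point $e$ satisfies $e\geq t+w/2$ and is within $5b$ of $Z$, so $e\geq t+\mu-5b$. Thus $[t+2b,t+\mu-5b]$ lies in the convex hull of the cluster of $x^*$, and contains at least $\mu/4M$ points of $O$.

Follow these points under $T_t$ and $T_t^{-1}$ along the chain. As long as they are at distance at least $b$ from the ends of the cells, they use the same branch of $F$ as the cells do. Their displacement then differs from that of the cells by at most $1$ at each step. Since $h\leq b$, they remain at that distance along the whole chain. They do not fall in the hole, which lies in the initial cell. They do not reach $q$, which is within $1$ of $Z$. Hence $\#O\geq h\mu/4M$.

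We have shown that $\mu\leq20b+4M\xi L/h$. Summing over the cells, chain by chain, and then over the types and the pairs $(b,w)$, these parameters have measure at most $CM\xi L+o(L)$.

\medskip
Adding the three cases over the possible values of $M$ gives
\[C\big(M_0^{-8\nu_k}+M_k\,\xi\big)L+o(L).\]
It remains to choose $M_0$ large, then $L$ large and $\xi$ small.\qed

\section{Vertical segments between gates}

\subsection{Passes}\label{ss:passes}

In this subsection and the next one we consider a sequence $X_{v_n}$, each equipped with a finite family of disjoint gates of clearance at least $\rho$. One of them, $\alpha$, has mass $\delta\to0$. We assume that $\delta\lesssim\rho$ and that the sequence is generic at scale $\delta$. Put $r_1=\min(\rho,\delta)/4$, so that $r_1\asymp\delta$.

Let $\gamma:[0,T]\to X_v$ be a piece of a regular leaf that starts on $\alpha$ and stops at the next gate that it meets. We write everything for $\gamma$ going up. The case where it goes down is symmetric.

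A \emph{pass} is a time $t$ at which a horizontal segment of length less than $r_1$ joins $\gamma(t)$ to a zero. It is a left or a right pass according to the side of the zero, and the length of the segment is its \emph{distance}. A \emph{record} is a pass whose distance is smaller than that of all earlier passes on the same side. Let $d^-$ and $d^+$ be the least distances of a left and of a right pass, with value $r_1$ if there is none.

While a leaf is within horizontal distance $r_1$ of a gate, it has no pass, and during each such stay it crosses the gate. Consequently, the vertical lines of a zero-free strip within $r_1$ of $\gamma$ cross the same gates as $\gamma$.

Genericity will be used in the following form, which is immediate from the definition.
\begin{itemize}
\item[(G)] If a leaf has two passes at distance $o(\delta)$, and no pass at distance less than $c\delta$ between them, where $c>0$ is fixed, then for large $n$ they occur at the same zero.
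\end{itemize}

\begin{lemma}\label{l:records}
There are at most $2s$ records, and $(d^-+d^+)T\leq2$.
\end{lemma}

\begin{proof}
At a record, the vertical line through the zero is one of the $2s$ incoming separatrices. Followed downwards, it first meets $\alpha$ at a point determined by the side and the distance of the record. Since $2r_1<\delta$, different records give different points, hence different separatrices.

The vertical lines at signed distances in $(-d^-,d^+)$ from $\gamma$ run from distinct points of $\alpha$ to the next gate, so they are disjoint. Their length is a positive affine function of the distance, with value $T$ at zero. They fill an area at least $(d^-+d^+)T/2$.
\end{proof}

We say that $\gamma$ is \emph{pinched} if $d^-+d^+\ll\delta$. This is the case when $T\delta\to\infty$.

\subsection{Traps}

Suppose that the strip of an upper half-disc at a zero $z$ ends at $z$. It then contains a saddle connection from $z$ to itself. By \eqref{eq:glue}, this loop makes an angle $\pi$ on exactly one side, so it bounds a cylinder on that side. This is where the simplicity of the zeros matters.

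\begin{definition}\label{d:trap}
Let $r\leq r_1$ and $0<\eps\leq r/100$. The segment $\gamma$ \emph{falls into a trap of size $r$ and defect $\eps$} if there is a zero $z$, with lower half-discs $P_1,P_2$ and an upper half-disc $P'$, such that:
\begin{itemize}
\item[(T1)] the $r$-strip of $P_1$ crosses $\alpha$ entirely before meeting a zero;
\item[(T2)] the $r$-strip of $P'$ meets no gate and ends in $P_2$, with offset $\pm\eps$;
\item[(T3)] $\gamma$ crosses the loop $\sigma$ contained in this last strip, entering the maximal cylinder $\mathcal C$ that $\sigma$ bounds on its side of angle $\pi$.
\end{itemize}
\end{definition}

\begin{lemma}\label{l:trap}
Suppose that $\gamma$ is pinched. Then, along a subsequence and for every small enough constant $c>0$, it falls into a trap of size $c\delta/2$ and defect $o(\delta)$. Moreover, its first pass at distance less than $c\delta$ has distance $o(\delta)$, occurs at the zero of the trap, and arrives through $P_1$.
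\end{lemma}

\begin{proof}
By Lemma \ref{l:records}, we may assume that each record has distance either $o(\delta)$ or at least $c\delta$, where $c\delta\leq r_1$. Let $t_1$ and $t_2$ be the first left and the first right record at distance $o(\delta)$. By symmetry we may assume that $t_1<t_2$.

The band of width $c\delta$ on the right of $\gamma$, from $\alpha$ up to time $t_2$, contains no zero. It is embedded, as in Lemma \ref{l:records}. A left pass before $t_2$ at distance less than $c\delta$ lies on a horizontal separatrix pointing to the right, which then crosses the band. Two such crossings by the same separatrix would overlap. So there are at most $2s$ such passes.

After extracting a subsequence and decreasing $c$, all the passes in $[0,t_2]$ at distance less than $c\delta$ therefore have distance $o(\delta)$. Call them close. The first one is $t_1$, and all of them except $t_2$ are left passes. By (G) they occur at a single zero $z$. Put $r=c\delta/2$, and label the half-discs so that $\gamma$ arrives through $P_1$ at time $t_1$. Then (T1) holds, and $\gamma$ leaves through $P_2'$ by \eqref{eq:glue}.

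At a later close pass, the $r$-strip of the half-disc of arrival meets $z$ before any gate. So this half-disc is $P_2$. In particular, the second close pass shows that the $r$-strip of $P_2$ ends in $P_2'$. If this second pass were a left pass, $\gamma$ would leave it through $P_1'$. The third one would then show that the same strip ends in $P_1'$, which is absurd.

So the second close pass is $t_2$, and (T2) holds with $P'=P_2'$. The defect is the sum of the distances of the two passes. The loop $\sigma$ has its angle $\pi$ on the left, and $\gamma$ crosses it from right to left. This is (T3).
\end{proof}

\subsection{Moving the zero of a trap}

Consider a trap of size $r$ and defect $\eps$ in a surface $X_{v^*}$. The cylinder $\mathcal C$ has horizontal width at least $r-\eps$. Let $\beta$ be its closed geodesic at horizontal distance $r/4$ from $\sigma$. It is a gate of mass $\eps$.

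Let $Q'\subset V$ be a cube containing $v^*$, of side between $r/200$ and $r/100$. The gates $\alpha$ and $\beta$ persist over $Q'$, and $\beta$ keeps clearance at least $r/5$. For $v\in Q'$ and $x\in\beta$, let $N_v(x)$ be the number of times that the leaf of $x$ crosses $\alpha$ before returning to $\beta$.

\begin{lemma}\label{l:cross}
For every $\theta>0$ there is $\xi>0$, depending only on $\theta$ and $g$, such that
\[|\{(v,x)\in Q'\times\beta:N_v(x)+1\leq\xi r/\eps\}|\leq\theta\,|Q'|\,\eps.\]
\end{lemma}

\begin{proof}
Let $z=z_j$. By symmetry we assume that $P'=P_2'$, so that $\mathcal C$ is on the left of $\sigma$. Center the coordinate $u$ at $v_j^*$ and put $t=v_j-v_j^*$. We let $t$ vary and fix the other coordinates of $v$.

The middle halves of the strips in (T1) and (T2) persist over $Q'$. So a leaf that leaves through $P_2'$ at $u$, with $|u|<r/2$, arrives through $P_2$ at $u-\eps$. Let $J$ be the segment $-r/4<u<r/4$ of the diameter of $P_1$, and $J'$ the segment $-r/4<u<r/4-\eps$ of the diameter of $P_1'$. By \eqref{eq:glue}, a leaf arriving at $u\in J$
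\begin{itemize}
\item leaves through $u\in J'$ if $u<t$;
\item follows $\sigma$ once and leaves through $u-\eps\in J'$ if $u>t+\eps$;
\item crosses $\sigma$, and then $\beta$, if $t<u<t+\eps$.
\end{itemize}
Every crossing of $J'$ or of $\beta$ arises in this way. After translating and dividing lengths by $\eps$, this is the map $\iota_t$ of Section \ref{s:hole}, with $L=r/2\eps-1$.

Let $F:J'\to J$ be the first hit map. It is injective, and it is a translation on each of at most $2s+3$ intervals. We claim that it does not depend on $t$. The gluing depends on $t$ only where $|u|\leq r/100$, and such points of the diameter of $P_1$ belong to $J$. A leaf arriving at such a point $u$ through $P_2$ has left through $P_2'$ at $u+\eps$. It came there either from $J$, or again through $P_2$. Repeating this, we see that it has crossed $J$ since its last crossing of $J'$. This proves the claim.

The return segment of almost every $x\in\beta$ thus meets $J$ along the orbit $O_t$ of a point $q\in J\setminus F(J')$. For each $t$, the map $x\mapsto q$ preserves measure and is a bijection up to null sets.

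A leaf followed downwards from $J$ stays in the strip of (T1) until it crosses $\alpha$. It does not meet $J$ meanwhile, since this part of the strip has clearance at least $3r/4$ in $X_{v^*}$. Hence $N_v(x)+1\geq\#O_t$. The range of $t$ has length at least $r/200$, so Proposition \ref{p:hole} and Fubini's theorem give the result.
\end{proof}

\section{Birkhoff averages and heavy gates}

In this section and the next one we assume that Theorem \ref{t:main} is false.

\subsection{Uniform averages}

Two distinct ergodic measures of a minimal component differ on each of its open subsets. By countability, there are a disc $D$ outside the cones, a Lipschitz function $\varphi$ supported outside the cones, and $\eta>0$, with the following property. For a set of $v$ of positive outer measure, there exist $y_1,y_2\in D$ such that:
\begin{itemize}
\item the leaf of $y_i$ in $X_v$ is regular, and both its halves are dense in $D$;
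\item the forward and backward averages of $\varphi$ at $y_i$ have a common limit;
\item these two limits differ by at least $4\eta$.
\end{itemize}
These are Borel conditions on $(v,y_1,y_2)$. By the Jankov--von Neumann theorem \cite[Theorem 18.1]{Kec}, the set of such $v$ is measurable and we can choose $y_i=y_i(v)$ measurably.

Let $\varphi_v^*(x)$ be the common limit of the forward and backward averages at $x$, where it exists. Let $e_T(v,x)$ be the supremum, over the vertical segments through $x$ of length at least $T$, of the distance between $\varphi_v^*(x)$ and the average of $\varphi$ on the segment. By the theorems of Birkhoff and Egorov, there is a set $E$ of such parameters, of positive measure, such that
\begin{equation}\label{eq:uniform}
e_T(v,y_1(v))+e_T(v,y_2(v))+\int_{X_v}e_T(v,\cdot)\longrightarrow0\quad\text{as }T\to\infty,
\end{equation}
uniformly in $v\in E$. We compare averages inside thin rectangles, as in the criteria of Boshernitzan \cite{Bo} and Masur \cite{Ma92}.

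\begin{lemma}\label{l:rect}
Let $v_n\in E$, and let $R_n\subset X_{v_n}$ be embedded rectangles whose widths tend to $0$ and whose heights $h_n$ tend to infinity. Let $a_n$ be the average of $\varphi$ on $R_n$. Then the average on each vertical line of $R_n$ is $a_n+o(1)$, and $\varphi_{v_n}^*=a_n+o(1)$ on $R_n$ outside a set of area $o(1)$.
\end{lemma}

\begin{proof}
The first assertion holds because $\varphi$ is Lipschitz. It gives $|\varphi^*_{v_n}-a_n|\leq e_{h_n}(v_n,\cdot)+o(1)$ on $R_n$, and \eqref{eq:uniform} gives the second one.
\end{proof}

Given $a\in\R$, put $U_v=\{x:|\varphi_v^*(x)-a|<\eta\}$. This set is a union of leaves.

\begin{definition}
A sequence of gates $\alpha_n\subset X_{v_n}$ of mass $\delta_n\to0$ is \emph{heavy} if
\[\int_{A_n\cap U_{v_n}}\tau_{\alpha_n}\,|dx|\gtrsim1\]
for all measurable sets $A_n\subset\alpha_n$ with $|A_n|\gtrsim\delta_n$. Gates $\alpha_n$ that persist over sets $E_n\subset E$ are \emph{heavy over $E_n$} if they are heavy for every choice of $v_n\in E_n$.
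\end{definition}

\subsection{The first heavy gate}

\begin{lemma}\label{l:first}
There are $a\in\R$, cubes $Q_n$ of side $\rho_n\to0$ with $|E\cap Q_n|\gtrsim|Q_n|$, and gates $\alpha_n$ of mass $\asymp\rho_n$, such that $\alpha_n$ has clearance more than $\rho_n$ over $Q_n$, meets $D$, and is heavy over $E\cap Q_n$.
\end{lemma}

\begin{proof}
Let $v_0\in E$ be a density point of $E$. Apply Lemma \ref{l:cyl} to the minimal component of $X_{v_0}$ that contains $D$, and let $\alpha$ be the core of the cylinder. Long vertical segments of this component meet any given disc in $D$, and $\alpha$ follows such a segment closely. So $\alpha$ meets $D$ for large $n$.

If $S$ is the area of the cylinder, its horizontal width is $W=S/\ell\gtrsim\delta$, and a leaf crosses it in time $H=S/\delta$. Choose $\rho\asymp\delta$ with $\rho\leq\min(W,\delta)/100$, and let $Q$ be the cube of side $\rho$ centered at $v_0$.

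A rectangle of width $\rho$ and height $H/2$ centered on $\alpha$ is embedded in the cylinder, and each of its vertical lines crosses $\alpha$. It has area $\gtrsim1$ and clearance at least $W/5$, so it persists over $Q$. Cover $\alpha$ by a bounded number of such rectangles, consecutive ones overlapping in an area $\gtrsim1$. The averages of $\varphi$ on them do not depend on $v\in Q$. By Lemma \ref{l:rect} they agree up to $o(1)$, and we may assume that they converge to a number $a$.

By the same lemma, for $v_n\in E\cap Q_n$ the set $U_{v_n}$ contains these rectangles up to an area $o(1)$. Hence $|\alpha\setminus U_{v_n}|\ll\delta$. Since $\tau_\alpha\geq H\gtrsim1/\delta$, the gate is heavy.
\end{proof}

We fix this value of $a$. For $v\in E$ we choose measurably $y(v)\in\{y_1(v),y_2(v)\}$ such that
\begin{equation}\label{eq:far}
|\varphi_v^*(y(v))-a|\geq2\eta.
\end{equation}

\subsection{The chosen point stays away from heavy gates}

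\begin{lemma}\label{l:away}
Let $v_n\in E$, and let $\alpha\subset X_{v_n}$ be heavy, of mass $\delta$ and clearance $\gtrsim\delta$. Suppose that the sequence is generic at scale $\delta$. If a vertical segment of length $t_n$ joins $y(v_n)$ to a point $p\in\alpha$, then $t_n\delta_n\to\infty$.
\end{lemma}

\begin{proof}
Suppose that $t_n\lesssim1/\delta$ along a subsequence. We use \S\ref{ss:passes} with $\alpha$ as the only gate. Let $\gamma^+$ and $\gamma^-$ be the upward and downward return segments of $p$.

Suppose first that both are pinched. Lemma \ref{l:trap} gives a trap for each of them, and by (G) both are at the same zero $z$. The leaf leaves $z$ through an upper half-disc $P''$, goes through $p$, and arrives at $z$ through the half-disc $P_1$ of the upward trap. The loop of the upward trap ends in $P_2$, so it does not start in $P''$. By the downward version of (T2), the loop of the downward trap does not lie in the strip of $P''$ either. So both loops lie in the strip of the other upper half-disc, and they coincide. But leaves cannot enter $\mathcal C$ through $\sigma$ both upwards and downwards. This contradicts (T3).

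So, along a subsequence, one of $\gamma^\pm$ has $d^+\gtrsim\delta$ or $d^-\gtrsim\delta$. It is then a side of an embedded parallelogram of width $\asymp\delta$, made of return segments of a common length $T$. We have $T\lesssim1/\delta$ by Lemma \ref{l:records}, and $T\gtrsim1/\delta$ because $\alpha$ is heavy.

The height of $\alpha$ is $\lesssim1/\delta$. So for a small fixed $c>0$, the parallelogram contains a rectangle of width $c\delta$ and height $T/2$ with one side on the leaf of $p$. As $\alpha$ is heavy, this rectangle meets $U_{v_n}$ in an area $\gtrsim1$. By Lemma \ref{l:rect}, the average of $\varphi$ on that side is within $\eta+o(1)$ of $a$.

On the other hand, that side has length $\asymp1/\delta$ and lies within time $O(1/\delta)$ of $y(v_n)$. By \eqref{eq:uniform}, its average is $\varphi^*_{v_n}(y(v_n))+o(1)$. This contradicts \eqref{eq:far}.
\end{proof}

\section{Proof of Theorem \ref{t:main} by induction on the number of gates}

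We prove the following statement for every $k\geq1$.

\medskip
\noindent$(S_k)$: There are cubes $Q_n\subset V$ of side $\rho_n\to0$, sets $E_n\subset E\cap Q_n$ with $|E_n|\gtrsim|Q_n|$, and disjoint gates $\alpha^1_n,\dots,\alpha^k_n$ of clearance more than $\rho_n$ over $Q_n$, such that:
\begin{enumerate}
\item $\alpha^1$ meets $D$, $|\alpha^k|\ll\dots\ll|\alpha^1|$, and $|\alpha^k|\lesssim\rho$;
\item $\alpha^k$ is heavy over $E_n$;
\item for every $v\in E_n$, a vertical segment whose interior meets no gate joins $y(v)$ to $\alpha^k$.
\end{enumerate}
\medskip

Gates with different masses are essential and not isotopic. So $(S_{3g-2})$ is impossible on a surface of genus $g$, and this contradiction will prove the theorem.

Lemma \ref{l:first} gives $(S_1)$, because both halves of the leaf of $y(v)$ are dense in $D$. Assume $(S_k)$, and write $\alpha=\alpha^k$ and $\delta=|\alpha|$.

\medskip
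\emph{Step 1: traps of uniform size.} By Remark \ref{r:generic}, we may assume that every sequence of parameters in $E_n$ is generic at scale $\delta$. Keeping half of $E_n$, and reversing the vertical direction if necessary, we may assume that the segment in (3) goes up from $\alpha$. Reversing the direction does not affect heaviness, since the return map to a gate preserves measure.

Extend this segment beyond $y(v)$ up to the next gate, and call the result $\gamma_v$. By Lemmas \ref{l:away} and \ref{l:records}, $\gamma_{v_n}$ is pinched for every choice of $v_n\in E_n$.

Let $E_n(j,\theta)$ be the set of $v\in E_n$ such that $\gamma_v$ falls into a trap of size $\delta/j$ and defect at most $\theta\delta$. We claim that for some integer $j$,
\[\inf_{\theta>0}\ \limsup_n\frac{|E_n(j,\theta)|}{|E_n|}>0.\]
Otherwise, for each $j$ choose $\theta_j$ such that this upper limit is less than $2^{-j-1}$. If $j(n)$ tends to infinity slowly enough, the sets $E_n(j,\theta_j)$ with $j\leq j(n)$ do not cover $E_n$. Points $v_n$ outside them contradict Lemma \ref{l:trap}.

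Thus, after extracting a subsequence and shrinking $E_n$, we still have $|E_n|\gtrsim|Q_n|$, and every $\gamma_v$ with $v\in E_n$ falls into a trap of size $r=\delta/j$ and defect $o(\delta)$.

\medskip
\emph{Step 2: the new gate.} Divide $Q_n$ into cubes of side $\rho'$ between $r/200$ and $r/100$. There are one such cube $Q_n'$ and a set $E_n'\subset E_n\cap Q_n'$, with $|E_n'|\gtrsim|Q_n'|$, on which the data $z,P_1,P'$ of the trap are constant. Choose $v^*\in E_n'$, and let $\beta$ be the gate associated with its trap. Its mass is $\eps\ll\delta\asymp\rho'$, and its clearance is more than $\rho'$ over $Q_n'$.

Let $v\in E_n'$. By Lemma \ref{l:link}(1), the loop $\sigma$ of its trap is the continuation of the loop of $v^*$, so its cylinder $\mathcal C$ contains $\beta$. A gate that meets the interior of $\mathcal C$ either crosses $\sigma$ or has mass $\eps$. For the gates $\alpha^i$, the first option is excluded by (T2) and the second one by (1).

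So $\beta$ is disjoint from the previous gates. Moreover $\gamma_v$, which enters $\mathcal C$, crosses $\beta$ before it stops. Since $y(v)$ lies on $\gamma_v$, properties (1) and (3) hold with $\alpha^{k+1}=\beta$.

\medskip
\emph{Step 3: the new gate is heavy.} By Lemma \ref{l:cross} and Markov's inequality, for each $i\geq1$ there is $\xi_i>0$, independent of $n$, such that
\begin{equation}\label{eq:many}
|\{x\in\beta:N_v(x)+1\leq\xi_ir/\eps\}|\leq2^{-i}\eps
\end{equation}
for all $v\in Q_n'$ outside a set of measure $2^{-i-1}|E_n'|$. Remove all these sets from $E_n'$. At least half of it remains.

Let $v_n\in E_n'$, and let $A\subset\beta$ satisfy $|A|\geq2^{1-i}\eps$ for a fixed $i$. Consider the crossings of $\alpha$ by the return segments of the points of $A$, omitting the last crossing on each segment. Let $B\subset\alpha$ be the set that they form. The return segments are disjoint, so \eqref{eq:many} gives
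\[|B|\geq2^{-i}\eps\,(\xi_ir/\eps-2)\gtrsim\delta.\]
The return segments to $\alpha$ of the points of $B$ are disjoint pieces of the return segments to $\beta$ of the points of $A$. As $U_{v_n}$ is a union of leaves and $\alpha$ is heavy,
\[\int_{A\cap U_{v_n}}\tau_\beta\,|dx|\ \geq\ \int_{B\cap U_{v_n}}\tau_\alpha\,|dx|\ \gtrsim\ 1.\]
So $\beta$ is heavy over $E_n'$. This proves $(S_{k+1})$, and Theorem \ref{t:main}.\qed

\section{Morse forms and interval exchanges}

\begin{proof}[Proof of Corollary \ref{c:morse}]
Put $\zeta_v=\zeta+\sum v_j\,dh_j$. For small $v$, this form has the same zeros as $\zeta$. A connection between distinct saddles $p_i$ and $p_j$ forces $v_j-v_i$ to lie in a countable set. It is therefore enough to prove the result near each parameter without such a connection, and we may assume that this parameter is $0$.

All saddle connections of $\zeta$ are then loops. The perturbation is exact, so these loops persist for small $v$, and the periodic components remain periodic. Let $N$ be a minimal component of $\zeta$ and let $\Gamma\subset N$ be a closed transversal. The return map to $\Gamma$ is an exchange of arcs. It has two discontinuities for each saddle of $N$ without a loop, and none for a saddle with a loop. The decomposition of $N$ into flow boxes over $\Gamma$ persists. In the coordinate given by a primitive of $\zeta_v$, the return map keeps the same translations, and the two discontinuities coming from $p_j$ move by $v_j$.

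Collapse each boundary loop of $N$ to a regular point. We obtain an oriented measured foliation of a closed surface, with simple saddles and no saddle connection. If the surface is a torus, the return map is an irrational rotation independent of $v$. Otherwise, by the realization theorem for measured foliations \cite{HM}, it is conjugate to the vertical foliation of a translation surface $X$ with simple zeros. By \eqref{eq:glue}, the surfaces $X_v$ have the same return maps to $\Gamma$ as the forms $\zeta_v$. Theorem \ref{t:main} and Fubini's theorem conclude the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:iet}]
Suspend $(\pi,\lambda)$ to a translation surface $X$ \cite{Ma82,Ve82}. The lengths are coordinates for the class of $dx$ in the cohomology relative to the zeros, and $\ker\Omega_\pi$ is the kernel of the restriction to absolute cycles. So the exchanges in $\lambda+\ker\Omega_\pi$ near $\lambda$ are return maps of the surfaces $X_v$, through a linear surjection $\R^s\to\ker\Omega_\pi$. Theorem \ref{t:main} applies to every coset of $\ker\Omega_\pi$ in $\mathcal A$, and we conclude by Fubini's theorem.
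\end{proof}

\end{document}
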